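# Long-Time Universality in the Small-Dispersion Limit of the Korteweg–de Vries Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Korteweg–de Vries equation with smooth periodic data when the dispersion tends to zero and the time tends to infinity. We prove that the local statistics of the solution converge to those of a stationary random solution, a soliton gas, which depends on the data only through their distribution function. This holds for every datum and every joint limit after an arbitrarily small random isospectral perturbation. For generic data and dispersion no randomness is needed if time tends to infinity first. The moments of the limit are given by determinants. The underlying result is a classification. On potentials that are reflectionless above some energy, an ergodic invariant measure of the KdV hierarchy is determined by its density of states and depends continuously on it. In particular, finite-gap solutions have a thermodynamic limit. The proofs use the subharmonicity of growth rates, the weak continuity of Jacobians, and Darboux transformations.

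## 1. Introduction

We consider the Korteweg–de Vries (KdV) equation
$$
\partial_tq-6q\,\partial_xq+\epsilon^2\partial_x^3q=0,\qquad q(0,x;\epsilon)=V(x),\tag{1.1}
$$
where $V$ is a smooth, real, nonconstant function of period $1$. The substitution $u=-3q$ gives the form used in [2]. We put $a:=\min V$ and $b:=\max V$.

For small $\epsilon$ the solution follows the inviscid Burgers equation up to a gradient catastrophe. It then develops a dispersive shock wave with wavelength of order $\epsilon$, described formally by modulated finite-gap solutions [11]. The rigorous theory, for special classes of data, goes back to Lax and Levermore [21], Venakides [26], and Deift, Venakides and Zhou [7]. Claeys and Grava [5] proved that the profile is universal at the birth point of the shock wave and at its two edges. For the Benjamin–Ono equation with rational data, the shock wave was described in [1], and Blackstone, Miller and Mitchell [2] found the three corresponding universal profiles.

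These results concern bounded times, and their universality is confined to thin layers. Inside the shock wave the solution retains the details of the data. On a circle, however, the shock waves overlap again and again, and the number of phases is expected to grow without bound. One then asks whether the whole wave field becomes universal. This is the question of thermalization behind the experiment of Zabusky and Kruskal [27]. The physics literature predicts a *soliton gas*, or generalized Gibbs ensemble: a stationary random solution determined by the density of states alone [3, 9, 10]. To our knowledge, it has not been proved that this state is well defined as a random field, or that solutions approach it.

In this paper we prove both statements.

### 1.1. Asymptotic behavior at long times

#### 1.1.1. Formulation of main results

The *microscopic profile* of the solution at $(t,x)$ is
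$$
Q^\epsilon_{t,x}(s,y):=q(t+\epsilon s,\,x+\epsilon y;\epsilon).
$$
It solves KdV with $\epsilon=1$. In microscopic variables the KdV hierarchy reads
$$
\partial_{\tau_j}q=2\,\partial_yR_{j+1}[q],\qquad j=0,1,2,\dots,\tag{1.2}
$$
where $R_0=1$, $R_1=q/2$, $R_2=(3q^2-q'')/8,\dots$ are the Gelfand–Dickey polynomials. Thus $\tau_0=y$ and $\tau_1=4s$.

Fix positive numbers $\delta_2,\delta_3,\dots$ and integers $M_\epsilon\to\infty$. The *blurred datum* $V^\epsilon$ is obtained from $V$ by running the $j$th flow for a time $\tau_j=X_j/\epsilon$, for $2\le j\le M_\epsilon$. The $X_j$ are independent and uniform on $[0,\delta_j]$. Blurring changes none of the conserved quantities. We show in Section 2.2 that
$$
\|V^\epsilon-V\|^2_{L^2(0,1)}\le\sum_jC_j\delta_j\tag{1.3}
$$
with $C_j$ independent of $\epsilon$, so the perturbation can be made as small as one likes.

**Theorem 1.1 (long-time universality).** *There is a stationary random solution $Q(s,y)$ of KdV with $\epsilon=1$, bounded with all its derivatives, with the following properties.*

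1. *The law of $Q$ depends on $V$ only through the function $\lambda\mapsto|\{x\in[0,1]:V(x)\le\lambda\}|$.*
2. *Let $q$ solve (1.1) with the blurred datum, and let $(t,x)$ be uniform on $[0,T]\times[0,1]$, independent of the blurring. Then $Q^\epsilon_{t,x}\to Q$ in law in $C^\infty(\mathbb R^2)$ as $\epsilon\to0$ and $T\to\infty$.*

*No relation between $\epsilon$ and $T$ is required.*

The relaxation therefore takes place on a time scale independent of $\epsilon$. The theorem covers the cosine datum of [27]. The next result involves no randomness.

**Theorem 1.2 (unperturbed data).** *Suppose that the numbers $|\hat V(k)|^2$, $k\ge1$, are linearly independent over $\mathbb Q$, and let $q$ solve (1.1). For all small $\epsilon$ outside a countable set, every $x$, and every bounded continuous $F$ on $C^\infty(\mathbb R^2)$, the limit*
$$
\lim_{T\to\infty}\frac1T\int_0^TF(Q^\epsilon_{t,x})\,dt
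$$
*exists. As $\epsilon\to0$ it converges to $\mathbb EF(Q)$.*

The hypothesis is generic. It holds, for example, for $V(x)=(1-2r\cos2\pi x+r^2)^{-1}$ with $r\in(0,1)$ transcendental.

#### 1.1.2. Comparison with earlier small-dispersion results

The profiles in [2, 5] are deterministic, depend on finitely many local parameters, and occupy regions that shrink with $\epsilon$. The field $Q$ is random, depends on one function, and describes the solution on the whole period. Our proofs use neither analyticity of $V$ nor any restriction on the number of its humps.

We obtain no rate of convergence. We also do not know whether blurring can be dropped from Theorem 1.1. The argument uses the second-order Lax operator of KdV in an essential way, and the Benjamin–Ono analogue remains open.

### 1.2. The limiting random field

#### 1.2.1. Formulation of main results

Write $z=\lambda+i\eta\in\mathbb C_+$, and take principal square roots. Let $G(y;z)$ be the diagonal Green function of $-\partial_y^2+q$, and put
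$$
\kappa:=\frac i{2G},\qquad B_j(z):=\sum_{l=0}^jR_l\,z^{j-l}.
$$
Then $\sqrt z/\kappa\sim\sum_jR_jz^{-j}$ for large $z$. Let $\mathcal Q$ be the set of real potentials, bounded with all derivatives, such that for every $y$
$$
\kappa(y;z)=\sqrt{z-b}\,\exp\int_a^b\frac{\xi(y,\lambda')\,d\lambda'}{z-\lambda'},\qquad0\le\xi\le1.\tag{1.4}
$$
These are the potentials with spectrum in $[a,\infty)$ that are reflectionless on $(b,\infty)$. They include all finite-gap potentials with branch points in $[a,b]$. The set $\mathcal Q$ is compact in $C^\infty(\mathbb R)$, and (1.2) defines commuting continuous flows on it [19, 22].

An *equilibrium* is a probability measure on $\mathcal Q$ invariant under all these flows. It is *ergodic* if every set invariant under all the flows has measure $0$ or $1$. For an equilibrium we set
$$
p_j(z):=\mathbb E[B_j\kappa],\qquad h_j:=\operatorname{Im}p_j,\qquad\gamma:=h_0.
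$$
Here and below, imaginary parts are extended to the lower half-plane as even functions of $\eta$. The function $\gamma\ge0$ is the mean Lyapunov exponent, and $\Delta\gamma/2\pi$ is the density of states [16].

**Definition 1.3.** An equilibrium is a *soliton gas* if it has the following two properties.

* **(A)** $|h_j-c\gamma|$ is subharmonic on $\mathbb C$ for all $j\ge0$ and $c\in\mathbb R$.
* **(D)** For all $m\ge1$ and distinct $z_1,\dots,z_m\in\mathbb C_+$,
$$
\mathbb E\big[\kappa(z_1)\cdots\kappa(z_m)\big]=\frac{\det\big[p_{j-1}(z_i)\big]_{i,j=1}^m}{\det\big[z_i^{\,j-1}\big]_{i,j=1}^m}.\tag{1.5}
$$

**Theorem 1.4 (classification of equilibria).**

1. *Every ergodic equilibrium is a soliton gas.*
2. *A soliton gas is determined by $\gamma$. We denote it by $\nu_\gamma$.*
3. *If $\nu_{\gamma_k}$ are soliton gases and $\gamma_k\to\gamma$ on $\mathbb C_+$, then $\nu_\gamma$ exists and $\nu_{\gamma_k}\to\nu_\gamma$ weakly.*

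In particular, two ergodic equilibria with the same density of states coincide. By ergodic decomposition, every equilibrium is a mixture of soliton gases. We do not claim that every soliton gas is ergodic.

**Corollary 1.5 (thermodynamic limit).** *Take any sequence of finite-gap spectra with branch points in $[a,b]$ whose densities of states converge weakly. Then the finite-gap solutions with uniformly distributed phases converge in law. The limit depends only on the limiting density of states.*

**Corollary 1.6 (statistics of $Q$).** *The law of $Q(0,\cdot)$ is $\nu_\gamma$, where*
$$
\gamma=\operatorname{Im}p_0,\qquad p_0(z)=\int_0^1\sqrt{z-V(x)}\,dx.\tag{1.6}
$$
*Put*
$$
n(\lambda):=\frac12\int_0^1(\lambda-V)_+^{-1/2}dx,\qquad g(z,\lambda):=\frac1\pi\log\left|\frac{\sqrt{b-z}+\sqrt{b-\lambda}}{\sqrt{b-z}-\sqrt{b-\lambda}}\right|.
$$
*Let $p_j^0$ be the odd polynomial in $\sqrt{z-b}$ equal to $z^{j+1/2}+O(z^{-1/2})$. Then*
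$$
h_j(z)=\operatorname{Im}p_j^0(z)-\int_a^bg(z,\lambda)\,\frac{n(\lambda)}{\gamma(\lambda)}\,h_j(\lambda)\,d\lambda.\tag{1.7}
$$
*The values of $Q$ lie in $[2a-b,b]$. The moment $\mathbb E(-Q/2)^m$ is the coefficient of $(z_1\cdots z_m)^{-1}$ in the expansion at infinity of the right side of (1.5) divided by $\prod_i\sqrt{z_i}$.*

Since $Q$ is bounded, these moments determine its one-point distribution.

#### 1.2.2. Comparison with soliton gas theory

The thermodynamic limit has been studied mainly on the spectral side [9, 10, 20]. For $j=1$, (1.7) is El's equation of state [9], with $-4h_1/\gamma$ the effective soliton velocity. Corollary 1.5 gives convergence of the wave field itself, with no assumption on the positions or widths of individual bands. The gases constructed in [15] are deterministic limits of multisoliton solutions. White noise, shown to be invariant in [18], lies outside $\mathcal Q$.

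Determinant formulas for averages over one finite-gap torus appear in [11, 24]. A one-point distribution for the defocusing nonlinear Schrödinger equation was derived nonrigorously from the Bose gas in [8].

We borrow three ideas: the subharmonicity of growth rates [6], the weak continuity of Jacobians [25], and the use of Darboux transformations to move a Dirichlet eigenvalue from one half-line to the other [14]. Condition (A) is modeled on Kruzhkov's entropy inequalities.

## 2. Setup

### 2.1. Weyl functions and the hierarchy

We recall classical facts [12, 13]. Let $q$ be bounded with all derivatives, and let $\psi_\pm$ be the solutions of $-\psi''+q\psi=z\psi$ that decay at $\pm\infty$. The Weyl functions $m_\pm:=\pm\psi_\pm'/\psi_\pm$ are Herglotz functions, with $m_\pm=i\sqrt z+O(z^{-1/2})$ as $z\to i\infty$. They depend continuously on $q$ under bounded, locally uniform convergence. Their values at one point $y$ determine $q$. Also
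$$
\kappa=\frac{m_++m_-}{2i}.
$$

Along (1.2), $\psi_\pm$ can be normalized to satisfy $\partial_{\tau_j}\psi=B_j\psi'-\frac12B_j'\psi$, where the prime is $\partial_y$. Then $\psi_+\psi_-/G$ is constant, and the phase $S:=\frac1{2i}\log(\psi_+/\psi_-)$, normalized by $S(0;z)=0$, satisfies
$$
\partial_{\tau_j}S(\tau;z)=B_j\kappa.\tag{2.1}
$$
Since $B_j$ is monic of degree $j$,
$$
\det\big[\partial_{\tau_{j-1}}S(\tau;z_i)\big]_{i,j=1}^m=\det\big[z_i^{\,j-1}\big]\,\prod_{i=1}^m\kappa(z_i).\tag{2.2}
$$

Call a holomorphic function $p$ on $\mathbb C_+$ *real at infinity* if, for large $|z|$, $p(z)/\sqrt z$ is a real Laurent series in $z$ with finitely many positive powers. By (1.4), for $q\in\mathcal Q$ the function $B_j\kappa=z^{j+1/2}+O(z^{-1/2})$ is real at infinity, uniformly in $q$. The same is then true of averages of these functions and of their limits.

A solution of (1.2) with values in $\mathcal Q$ is determined by its initial profile. Indeed, $m_+$ and $-m_-$ form one analytic function of $\sqrt z$ near infinity, and the derivatives of $q$ are polynomials in its Laurent coefficients. Its restriction to a large circle therefore obeys a locally Lipschitz differential equation. Thus it suffices to study the laws of profiles.

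### 2.2. The limit $\epsilon\to0$

Let $\mathcal T_\epsilon$ be the torus of potentials of period $1/\epsilon$ that are isospectral to $y\mapsto V(\epsilon y)$. The flows (1.2) act on it by translations [17, 23].

**Lemma 2.1.** *For small $\epsilon$, the potentials in $\mathcal T_\epsilon$ and all their derivatives are bounded uniformly in $\epsilon$. Every limit in $C^\infty(\mathbb R)$ of points of $\mathcal T_\epsilon$, as $\epsilon\to0$, lies in $\mathcal Q$. The quantity $\epsilon\int_0^{1/\epsilon}\kappa\,dy$ is constant on $\mathcal T_\epsilon$ and converges to the function $p_0$ in (1.6).*

*Proof.* Fix $\delta>0$ and $k$. For $\lambda\ge b+\delta$ there are no turning points, and the WKB expansion gives the Floquet discriminant as
$$
2\cos(\vartheta(\lambda)/\epsilon)+O\big((\epsilon/\lambda)^{2k}\big),\qquad\vartheta'(\lambda)\asymp\lambda^{-1/2}.
$$
In a spectral gap, therefore, $|\sin(\vartheta/\epsilon)|\le C(\epsilon/\lambda)^k$. So the gaps meet $[\lambda,\lambda+1]$ in a set of measure at most $C(1+\epsilon\sqrt\lambda)(\epsilon/\lambda)^k$.

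The argument of $G$ is $0$ below $a$, is $\pi/2$ on the spectrum, and lies in $[0,\pi]$ elsewhere. Hence (1.4) holds on $\mathcal T_\epsilon$ with an additional integral over the gaps in $(b,\infty)$, on which $|\xi|\le\frac12$. All moments of this additional part tend to zero.

It follows that each $R_j$ is uniformly bounded. Now $R_{j+1}$ is a nonzero multiple of $q^{(2j)}$ plus monomials containing at most $2j-2$ derivatives in total. By induction and the Landau–Kolmogorov inequality, every derivative of $q$ is uniformly bounded. Passing to a weak-$*$ limit of $\xi$ shows that limits satisfy (1.4).

Finally, $\int_0^{1/\epsilon}\kappa\,dy$ is the Floquet exponent, which is determined by the spectrum. For $q=V(\epsilon\,\cdot)$, continuity of the Weyl functions gives $\kappa-\sqrt{z-V(\epsilon y)}\to0$ uniformly in $y$. $\square$

In the variables $x$ and $X_j=\epsilon\tau_j$, (1.2) is a conservation law with bounded flux $-2R_{j+1}$. Hence $|\langle V^\epsilon-V,V\rangle|\le\frac12\sum C_j\delta_j$. Since $\|V^\epsilon\|=\|V\|$, we have $\|V^\epsilon-V\|^2=2\langle V-V^\epsilon,V\rangle$, and (1.3) follows.

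### 2.3. Structure of the proofs

The proofs of Theorems 1.1 and 1.4 have the same three steps.

1. Show that, on large scales, $S$ is close to a linear function of the times.
2. Deduce (A) from the subharmonicity of growth rates, and (D) from (2.2).
3. Show that (A), (D) and invariance under the flows determine the law.

Step 3 is common to both theorems and is carried out in Section 3.2. We first prove three lemmas.

#### 2.3.1. Subharmonicity

**Lemma 2.2.** *Let $q_k$ be solutions of (1.2), uniformly bounded with all derivatives, and let $L_k\to\infty$. Suppose that for two multi-times $X,X'$,*
$$
L_k^{-1}\operatorname{Im}\big[S_k(L_kX;z)-S_k(L_kX';z)\big]\to u(z),\qquad z\in\mathbb C_+.
$$
*Then $|u|$ extends to a subharmonic function on $\mathbb C$.*

*Proof.* Let $\mathbf M_k(z)$ be the transfer matrix of the Lax system from $L_kX'$ to $L_kX$. It is entire, real on $\mathbb R$, and unimodular. So $L_k^{-1}\log\|\mathbf M_k\|$ is subharmonic and nonnegative, and it is locally bounded by Gronwall's inequality.

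For fixed $z\in\mathbb C_+$, the values of $m_\pm$ stay in a compact subset of $\mathbb C_+$, and $\psi_\pm$ is a constant multiple of $G^{1/2}e^{\pm iS}$. Therefore
$$
\log\|\mathbf M_k\|=\big|\operatorname{Im}[S_k(L_kX)-S_k(L_kX')]\big|+O(1).
$$
The subharmonic functions thus converge to $|u|$ in $L^1_{\rm loc}$. $\square$

On the real axis, a difference of subharmonic functions is assigned its canonical values, the limits of its means over small circles.

**Lemma 2.3.** *Let $p$ and $p_0=\sqrt z+O(z^{-1/2})$ be real at infinity. Put $h=\operatorname{Im}p$, and suppose that $\gamma=\operatorname{Im}p_0$ is nonnegative and subharmonic.*

*(a) If $|h-c\gamma|$ is subharmonic for all $c\in\mathbb Z$, then on each disk*
$$
|h|\le C\gamma,\qquad|\Delta h|\le C\Delta\gamma,\qquad h\,\Delta h\ge0.
$$

*(b) If this holds for all $c\in\mathbb R$, then there is a locally bounded $v$ such that $\Delta h=v\Delta\gamma$, and $h=v\gamma$ almost everywhere for $\Delta\gamma$. For a given polynomial part of $p/\sqrt z$ there is at most one such $p$.*

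*Proof.* (a) On a large circle, $|h|\le C\gamma$ for some integer $C$, because both functions are real at infinity. Put $u=h-C\gamma$. The function $|u|$ is subharmonic and locally bounded, so it lies in $H^1_{\rm loc}$. The same is true of $u$, which is even and smooth off $\mathbb R$.

Test $\Delta|u|\ge0$ against the restriction of $u_+$ to the disk. This gives $\int|\nabla u_+|^2\le0$, so $h\le C\gamma$ in the disk. Similarly $h\ge-C\gamma$. Thus $C\gamma\pm h=|h\pm C\gamma|$ are subharmonic in the disk, which is the second inequality.

For differences $f$ of bounded subharmonic functions, one has $\Delta(f^2)=2f\Delta f+2|\nabla f|^2$. Applying this to $h$ and to $|h|$ gives $h\Delta h=|h|\Delta|h|\ge0$.

(b) By (a), $\Delta h=v\Delta\gamma$ with $v$ locally bounded. Applying (a) to $h-c\gamma$ gives
$$
(h-c\gamma)(v-c)\ge0\quad\text{for all }c\in\mathbb Q,\qquad\Delta\gamma\text{-a.e.}
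$$
Where $\gamma>0$ this forces $h=v\gamma$. Where $\gamma=0$ we have $h=0$.

If $\tilde h$ is a second such function, then $f=h-\tilde h$ satisfies $f\Delta f=(v-\tilde v)^2\gamma\Delta\gamma\ge0$. So $f^2$ is subharmonic and tends to zero at infinity, and $f=0$. $\square$

We shall also use the following remark. Suppose functions that are uniformly real at infinity converge in $\mathbb C_+$, and the moduli of their imaginary parts are subharmonic. The maximum principle bounds these moduli on every disk, so the limit has the same property.

#### 2.3.2. Averages of Jacobians

We write $\langle\cdot\rangle_{\mathcal B}$ for the average over a box $\mathcal B$.

**Lemma 2.4.** *Let $F,F^0:\mathcal B\to\mathbb C^m$ be smooth, with gradients bounded by $K$. Let $J$ be any minor of the Jacobian matrix. Then*
$$
\big|\langle J[F]-J[F^0]\rangle_{\mathcal B}\big|\le C\,\langle|F-F^0|\rangle_{\mathcal B}^{1/2},
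$$
*where $C$ depends only on $K$, the dimensions, and a lower bound for the sides of $\mathcal B$.*

*Proof.* Replace the components of $F$ by those of $F^0$ one at a time. By Piola's identity, $J[F]-J[F^0]$ is the divergence of a field bounded by $C|F-F^0|$. Integrate against a cutoff that equals $1$ at distance more than $\varrho$ from $\partial\mathcal B$. This gives the bound $C\varrho+C\varrho^{-1}\langle|F-F^0|\rangle_{\mathcal B}$, and we optimize in $\varrho$. $\square$

## 3. Analysis of equilibria. Proof of Theorem 1.4

### 3.1. Steps 1 and 2: Ergodic equilibria

Let $\nu$ be ergodic, and let $X$ be a multi-time with finitely many nonzero entries. By (2.1) and Birkhoff's theorem, $L^{-1}S(LX;z)$ converges almost surely as $L\to\infty$. Each derivative $\partial_{\tau_j}S$ is bounded, so the limit is unchanged when $q$ is moved by any of the flows. By ergodicity it equals its mean, $\sum_jX_jp_j(z)$. By equicontinuity, the convergence is almost surely locally uniform in $(X,z)$.

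Let $e_j$ denote the $j$th coordinate vector. Lemma 2.2 with $X=e_j$ and $X'=ce_0$ gives (A).

Next apply Lemma 2.4 on the unit cube, with $F_i=L^{-1}S(LX;z_i)$ and $F^0_i=\sum_jX_jp_j(z_i)$. By (2.2), the average of $\det[z_i^{j-1}]\prod_i\kappa(z_i)$ over the cube of side $L$ converges almost surely to $\det[p_{j-1}(z_i)]$. Taking expectations gives (D). This proves part 1.

### 3.2. Step 3: Recovery of the law

#### 3.2.1. The law of $\kappa$

For a soliton gas, Lemma 2.3(b) shows that $\gamma$ determines every $p_j$. By (D) it determines every expectation $\mathbb E\prod_i\kappa(z_i)$. These extend analytically to $z_i<a$, where $-i\kappa(z_i)$ are bounded real random variables. So $\gamma$ determines the law of the function $\kappa(0;\cdot)$.

Let $\rho_\pm$ be the measures in the Herglotz representations of $m_\pm(0;\cdot)$. The pair $(\rho_+,\rho_-)$ determines $q$, whereas $\kappa$ determines only $\rho:=\rho_++\rho_-$. Part 2 is therefore a consequence of the next proposition.

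**Proposition 3.1.** *Under any equilibrium, the conditional law of $(\rho_+,\rho_-)$ given $\rho$ is as follows. The continuous part of $\rho$ is divided equally between $\rho_+$ and $\rho_-$. Each atom of $\rho$ is given entirely to one of them, by independent fair coin tosses.*

#### 3.2.2. Invariance under Darboux transformations

Fix $z=\lambda+i\eta\in\mathbb C_+$, and put $m:=m_+(y;z)$ and $A:=\eta/\operatorname{Im}m$. Two successive Darboux transformations, based on $\psi_+(z)$ and its conjugate, produce the real potential
$$
T_zq:=q+2\partial_yA.
$$
They send a solution $f$ at energy $\zeta$ to $(z-\zeta)f+A(f'-mf)$, and they send Weyl solutions to Weyl solutions. Using $m'=q-z-m^2$, one finds that $\mu=f'/f$ is sent to
$$
\tilde\mu=A+\frac{(\lambda-\zeta+A\operatorname{Re}m)\,\mu-A|m|^2}{\lambda-\zeta-A\operatorname{Re}m+A\mu}.\tag{3.1}
$$
This Möbius map has determinant $(z-\zeta)(\bar z-\zeta)$, and its coefficients are real for real $\zeta$. It therefore preserves the spectrum and the reflectionless property, so $T_z$ maps $\mathcal Q$ into itself. By Darboux covariance of the hierarchy [12], $T_z$ commutes with the flows.

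Let tildes refer to $T_zq$. Putting $\mu=-m_-(\zeta)$ and $\zeta=z$ in (3.1) gives
$$
\tilde m_-(z)=-\bar m-A,\qquad\text{so}\qquad\operatorname{Im}\tilde m_-(z)=\operatorname{Im}m_+(z).\tag{3.2}
$$
Subtracting the images of $m_+(\zeta)$ and $-m_-(\zeta)$ gives
$$
\tilde m_++\tilde m_-=\frac{(z-\zeta)(\bar z-\zeta)(m_++m_-)}{\big(z-\zeta+A(m_+-m)\big)\big(z-\zeta-A(m_-+m)\big)}.
$$
As $\zeta\to z$ this tends to $(m-\bar m)/(1-A\,\partial_zm)$. Since $A=(z-\bar z)/(m-\bar m)$, we obtain
$$
\partial_zA=-\tilde G(y;z),\tag{3.3}
$$
where $\partial_z$ is the Wirtinger derivative.

**Lemma 3.2.** *Every equilibrium is invariant under $T_z$.*

*Proof.* Let $F(q)$ be a smooth real function of finitely many integrals $\int q\varphi_i\,dy$, with $\varphi_i\in C_c^\infty$. Invariance under (1.2) gives $\mathbb E\,DF(q)[\partial_yR_j]=0$ for all $j$. On $\mathcal Q$ the series $-2i\sqrt w\,G(y;w)=\sum R_jw^{-j}$ converges uniformly for large $w$. Hence
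$$
\mathbb E\,DF(q)[\partial_yG(\cdot\,;w)]=0\tag{3.4}
$$
for large $w$, and by analyticity for all $w\in\mathbb C_+$.

The image of an equilibrium under $T_z$ is again an equilibrium. Apply (3.4) to it with $w=z$. By (3.3), this gives $\partial_z\,\mathbb EF(T_zq)=0$. The function $\mathbb EF(T_zq)$ is real, so it is constant on $\mathbb C_+$. As $z\to i\infty$ we have $A=2\operatorname{Im}\sqrt z+O(|z|^{-1/2})$ uniformly, so $F(T_zq)\to F(q)$. The constant is therefore $\mathbb EF(q)$. $\square$

#### 3.2.3. Proof of Proposition 3.1

Write $\mathbf m=(m_+,m_-)$ for the pair of Weyl functions at $y=0$. Let $\mathbf m^\lambda$ be the pair obtained by moving the mass $\rho_+\{\lambda\}$, which may be zero, from $\rho_+$ to $\rho_-$. We claim that
$$
\mathbb E\int F(\mathbf m^\lambda,\lambda)\,\rho_+(d\lambda)=\mathbb E\int F(\mathbf m,\lambda)\,\rho_-(d\lambda)\tag{3.5}
$$
for all bounded Borel $F$ with compact support in $\lambda$. It suffices to treat continuous $F$.

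By Lemma 3.2 and (3.2), for every $\eta>0$,
$$
\mathbb E\int F(\mathbf m[T_zq],\lambda)\operatorname{Im}m_+(z)\,\frac{d\lambda}\pi=\mathbb E\int F(\mathbf m,\lambda)\operatorname{Im}m_-(z)\,\frac{d\lambda}\pi.\tag{3.6}
$$
The inner integrals are bounded uniformly on $\mathcal Q$ for $\eta\le1$. As $\eta\downarrow0$, the right side tends to the right side of (3.5).

To treat the left side, fix $q$. Put $W:=A|m|^2$, and let $\pi_\eta$ be the measure $\pi^{-1}\operatorname{Im}m\,d\lambda$, which converges vaguely to $\rho_+$. We make three observations.

* On a bounded interval $I$, we have $\int_IA\,d\pi_\eta=\eta|I|/\pi\to0$.
* Let $\lambda$ lie in a compact subset of a bounded open interval $I$. The Cauchy–Schwarz inequality in the Herglotz representation gives $|m|\le(\rho_+(I)/A)^{1/2}+C$. Thus $W^{1/2}\le\rho_+(I)^{1/2}+CA^{1/2}$.
* For $\varphi\in C_c(\mathbb R)$, Wiener's formula gives
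$$
\int\varphi W\,d\pi_\eta=\frac\eta\pi\int\varphi|m|^2d\lambda\longrightarrow\int\varphi(\lambda)\,\rho_+\{\lambda\}\,\rho_+(d\lambda).
$$

Consider a limit point of the images of $\pi_\eta$ under $\lambda\mapsto(\lambda,A,W)$. By the first two observations, $W$ is uniformly integrable, and the limit is carried by the set where $A=0$ and $W\le\rho_+\{\lambda\}$. By the third, $W=\rho_+\{\lambda\}$ almost everywhere. Also $|A\operatorname{Re}m|^2\le AW$, so $A\operatorname{Re}m$ tends to zero.

In the limit, (3.1) therefore becomes
$$
\tilde\mu=\mu-\frac{\rho_+\{\lambda\}}{\lambda-\zeta}.
$$
For $\mu=m_+$ and $\mu=-m_-$, this is the map $\mathbf m\mapsto\mathbf m^\lambda$. Dominated convergence in (3.6) now proves (3.5).

The map $\mathbf m\mapsto\mathbf m^\lambda$ does not change $\rho$. We make three choices of $F$.

First let $F$ vanish unless $\rho\{\lambda\}=0$. Then $\mathbf m^\lambda=\mathbf m$ on the left, and (3.5) says that the continuous parts of $\rho_+$ and $\rho_-$ agree almost surely.

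Next let $F$ vanish unless $\rho_+\{\lambda\}>0$. The left side is then zero. So $\rho_+$ and $\rho_-$ almost surely have no common atom.

Finally, enumerate the atoms $\lambda_1,\lambda_2,\dots$ of $\rho$ measurably in terms of $\rho$. Take $F=f(\mathbf m)\,1_{\{\lambda=\lambda_i\}}/\rho\{\lambda_i\}$, with $f$ bounded and vanishing when the $i$th atom is absent or too small. Then (3.5) says that the law of $\mathbf m$ is unchanged when the $i$th atom changes sides. This holds for every $i$. So, given $\rho$, the sides are independent and fair. $\square$

### 3.3. Completion of the proofs of Theorem 1.4 and Corollary 1.5

For part 3, let $\nu$ be a weak limit point of $\nu_{\gamma_k}$ on the compact set $\mathcal Q$. It is an equilibrium. The functions $B_j\kappa$ and $\prod\kappa(z_i)$ are continuous on $\mathcal Q$, so the $p_j$ converge and (D) holds for $\nu$. Property (A) holds by the remark after Lemma 2.3. By part 2, $\nu=\nu_\gamma$. This proves Theorem 1.4.

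On a finite-gap torus the flows are linear and span the tangent space, so Haar measure is an ergodic equilibrium. The functions $\gamma_k$ form a normal family. Any limit point is determined by its Laplacian and by its behavior at infinity. Weak convergence of the densities of states thus implies convergence of $\gamma_k$, and Corollary 1.5 follows. $\square$

## 4. Analysis of the small-dispersion limit. Proof of Theorems 1.1 and 1.2

In this section $p_0$, $\gamma$, $n$ and $g$ are the functions in Corollary 1.6. We have $\gamma>0$ on $(a,b)$, $\gamma=0$ on $[b,\infty)$, and $\Delta\gamma=2n(\lambda)\,d\lambda$ on $\mathbb R$. By Minkowski's inequality, $n\in L^{3/2}_{\rm loc}$.

The kernel $g$ is $1/\pi$ times the Green function of $\mathbb C\setminus[b,\infty)$. It is nonnegative and positive definite. We write
$$
(f,f')_g:=\int_a^b\!\!\int_a^bg(\lambda,\lambda')f(\lambda)f'(\lambda')\,d\lambda\,d\lambda'.
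$$

### 4.1. Step 1: The phase becomes linear

For $M\ge1$ and $T\ge1$, let
$$
\mathcal B:=[0,1]\times[0,T]\times\prod_{j=2}^M[0,\delta_j].
$$

**Proposition 4.1.** *There are functions $p_j=z^{j+1/2}+O(z^{-1/2})$, real at infinity and satisfying (A), and a function $\omega(T)$ tending to $0$ as $T\to\infty$, such that for each $z\in\mathbb C_+$*
$$
\limsup_{\epsilon\to0}\ \sup_{q\in\mathcal T_\epsilon}\ \inf_{c\in\mathbb C}\ \Big\langle\Big|\epsilon S(X/\epsilon;z)-\sum_{j=0}^MX_jp_j(z)-c\Big|\Big\rangle_{\mathcal B}\le C(z)\,\omega(T)^{1/2}.
$$
*Here $S$ is the phase of the solution of (1.2) that starts at $q$.*

The uniformity in $q$ is what will allow $T$ and $\epsilon$ to be unrelated in Theorem 1.1.

*Proof.* Take any sequence $\epsilon\to0$ and any points of $\mathcal T_\epsilon$. By (2.1) and Lemma 2.1, along a subsequence $\epsilon S(X/\epsilon;z)$ converges locally uniformly on $\mathbb R^{M+1}\times\mathbb C_+$ to a function $\Sigma(X;z)$. Its derivative in $X_j$ lies in the closed convex hull of $\{B_j\kappa:q\in\mathcal Q\}$. Hence $\Sigma(X;\cdot)$ is real at infinity and equals $\sum X_jz^{j+1/2}+O(z^{-1/2})$.

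Put $\Phi:=\operatorname{Im}\Sigma$. By Lemmas 2.1 and 2.2,
$$
\Phi(X+e_0)=\Phi(X)+\gamma,\qquad|\Phi(X)-\Phi(X')|\ \text{ is subharmonic}.\tag{4.1}
$$

**The slopes.** Let $p_j$ be a limit point of $L^{-1}\Sigma(Le_j;\cdot)$ as $L\to\infty$. Apply (4.1) with $X=Le_j$ and $X'=\lfloor cL\rfloor e_0$. This shows that $|h_j-c\gamma|$ is subharmonic for every real $c$. By Lemma 2.3(b), $p_j$ depends only on $\gamma$.

For the functions below, we write $2f_\eta$ for the density of $\Delta f$ on $(a,b)$. Lemma 2.3(b) gives
$$
(h_j)_\eta=\frac n\gamma\,h_j,\qquad|h_j|\le C\gamma\quad\text{on }(a,b).\tag{4.2}
$$
The function $h_j-\operatorname{Im}p_j^0$ is bounded, is harmonic off $[a,\infty)$, and vanishes on $[b,\infty)$ and at infinity. It is therefore the Green potential of its Laplacian. This is (1.7).

Put $v:=h_1/\gamma$ on $(a,b)$. Each level set of $v$ has measure zero. To see this, note that (1.7) and $n\in L^{3/2}$ make $h_1$ and $\gamma$ absolutely continuous on $(a,b)$, with derivatives given by the boundary values of $p_1'$ and $p_0'$. If $v=c$ on a set of positive measure, then by (4.2) both partial derivatives of $h_1-c\gamma$ vanish almost everywhere on that set. Privalov's theorem then gives $p_1'=cp_0'$, which contradicts the behavior at infinity.

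By dominated convergence,
$$
\omega(T):=\int_a^b\!\!\int_a^bg(\lambda,\lambda')\,n(\lambda)\,n(\lambda')\min\Big(1,\frac1{T|v(\lambda)-v(\lambda')|}\Big)d\lambda\,d\lambda'\longrightarrow0.
$$

**A monotone boundary relation.** By (4.1), Lemma 2.3(a) applies to $\Phi(X)-\Phi(X')$. Since $\Phi(0)=0$, we get $|\Phi(X)|\le C\gamma$ and $|\Delta\Phi(X)|\le C\Delta\gamma$ on each disk, locally uniformly in $X$. By Fubini's theorem we also get, for almost every $\lambda\in(a,b)$ and almost every pair $X,X'$,
$$
\big(\Phi(X)-\Phi(X')\big)\big(\Phi_\eta(X)-\Phi_\eta(X')\big)\ge0.
$$
For such $\lambda$ define
$$
\Theta_\lambda(\sigma):=\operatorname{ess\,sup}\{\Phi_\eta(X;\lambda):\ X\in\mathbb R^{M+1},\ \Phi(X;\lambda)<\sigma\}.
$$
This function is finite and nondecreasing. For almost every $X$ and all $\sigma$,
$$
\big(\Phi(X)-\sigma\big)\big(\Phi_\eta(X)-\Theta_\lambda(\sigma)\big)\ge0.\tag{4.3}
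$$
By (4.1), $\Theta_\lambda(\sigma+\gamma)=\Theta_\lambda(\sigma)+n$. Hence
$$
\Theta_\lambda(\sigma)=\frac n\gamma\,\sigma+c(\lambda)+n\,\theta_\lambda(\sigma/\gamma),\tag{4.4}
$$
where $\theta_\lambda$ has period $1$, mean zero, and $|\theta_\lambda|\le1$.

**The energy estimate.** Put
$$
\chi:=\Phi-\sum_jX_jh_j,\qquad\bar\chi:=\langle\chi\rangle_{\mathcal B},\qquad\tilde\chi:=\chi-\bar\chi,\qquad d:=\tilde\chi_\eta.
$$
As in the proof of (1.7),
$$
\tilde\chi(z)=-\int_a^bg(z,\lambda)\,d(\lambda)\,d\lambda.\tag{4.5}
$$
In (4.3) choose $\sigma=\sum_jX_jh_j+\bar\chi$, so that $\Phi-\sigma=\tilde\chi$. By (4.2) and (4.4),
$$
\Phi_\eta-\Theta_\lambda(\sigma)=d-f+\Big[\bar\chi_\eta-\frac n\gamma\bar\chi-c(\lambda)\Big],\qquad f:=n\,\theta_\lambda(\sigma/\gamma).
$$
The bracket does not depend on $X$, and $\tilde\chi$ has mean zero over $\mathcal B$. Averaging (4.3) therefore gives $\langle\tilde\chi\,(d-f)\rangle_{\mathcal B}\ge0$. Integrating in $\lambda$ and using (4.5), we find $\langle(d,d)_g\rangle_{\mathcal B}\le\langle(d,f)_g\rangle_{\mathcal B}$. By the Cauchy–Schwarz inequality,
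$$
\langle(d,d)_g\rangle_{\mathcal B}\le\langle(f,f)_g\rangle_{\mathcal B}.
$$

Now $\sigma/\gamma$ equals $X_0+X_1v(\lambda)$ plus terms independent of $X_0$ and $X_1$. Expand $\theta_\lambda$ and $\theta_{\lambda'}$ in Fourier series, and average first over $X_0\in[0,1]$ and then over $X_1\in[0,T]$. Parseval's identity gives
$$
\big|\langle f(\lambda)f(\lambda')\rangle_{\mathcal B}\big|\le n(\lambda)\,n(\lambda')\min\Big(1,\frac1{T|v(\lambda)-v(\lambda')|}\Big).
$$
Hence $\langle(d,d)_g\rangle_{\mathcal B}\le\omega(T)$.

Finally, $(d,d)_g$ is the Dirichlet integral of $\tilde\chi$ over $\mathbb C_+$. The function $\tilde\chi$ is the imaginary part of $\Sigma-\sum X_jp_j$ minus its mean over $\mathcal B$. That holomorphic function is real at infinity and is $O(z^{-1/2})$. The Dirichlet integral controls its derivative on compact subsets of $\mathbb C_+$ and, by reflection, on a large circle. It therefore controls its Laurent coefficients and its value at each $z\in\mathbb C_+$. This proves the stated bound along the subsequence, and hence the proposition. $\square$

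### 4.2. Steps 2 and 3: Completion of the proof of Theorem 1.1

The profile $Q^\epsilon_{t,x}(0,\cdot)$ is obtained from $V(\epsilon\,\cdot)$ by running the flows for times $X_j/\epsilon$, where $X_0=x$, $X_1=4t$, and the other $X_j$ are the blurring times. By Lemma 2.1, the laws of these profiles are tight, and any limit point $\nu$ as $\epsilon\to0$ and $T\to\infty$ is carried by $\mathcal Q$.

For fixed $j$, a bounded shift of $\tau_j$ changes the law of the times by $O(\epsilon)$ in total variation. So $\nu$ is an equilibrium.

Fix $M$, an integer $m\le M+1$, points $z_1,\dots,z_m$, and $T_0\ge1$. Condition on the $X_j$ with $j>M$. Cut the range $[0,4T]$ of $X_1$ into intervals of length $T_0$, leaving a remainder of relative length at most $T_0/4T$. Each interval gives a box to which Proposition 4.1 applies, for some starting point in $\mathcal T_\epsilon$.

On each box apply Lemma 2.4 to $F_i=\epsilon S(X/\epsilon;z_i)$. Use (2.1) for the minors of size $1$, and (2.2) for the leading minor of size $m$. In the limit we obtain, for $j\le M$,
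$$
\big|\mathbb E_\nu[B_j\kappa](z_1)-p_j(z_1)\big|+\Big|\det[z_i^{\,l-1}]\,\mathbb E_\nu\prod_i\kappa(z_i)-\det[p_{l-1}(z_i)]\Big|\le C\,\omega(T_0)^{1/4},
$$
where $C$ does not depend on $T_0$.

Letting $T_0\to\infty$ shows that $\nu$ satisfies (A) and (D), with Lyapunov exponent (1.6). By Theorem 1.4, $\nu=\nu_\gamma$. The limit point is therefore unique, and it depends only on the distribution function of $V$.

Let $Q$ be the KdV evolution of a profile with law $\nu_\gamma$. It is stationary. Lemma 2.1 and the uniqueness noted in Section 2.1 turn convergence of the profiles into convergence in $C^\infty(\mathbb R^2)$. $\square$

### 4.3. Proof of Theorem 1.2

Haar measure on $\mathcal T_\epsilon$ is invariant under all the flows. It is therefore its own average over any box $\mathcal B$. Proposition 4.1 is uniform on $\mathcal T_\epsilon$, so the argument of Section 4.2 shows that these Haar measures converge to $\nu_\gamma$. It remains to identify time averages with Haar averages.

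Put $\alpha=\epsilon^{-2}$. The function $\alpha\,q(\alpha t,x;\epsilon)$ solves KdV with unit dispersion, period $1$ and datum $\alpha V$. We use the following results from [17]. In Birkhoff coordinates this flow rotates the $k$th angle with a frequency $\Omega_k$ that is a real-analytic function of the datum. For small data with mean $c_0$,
$$
\Omega_k=(2\pi k)^3+12\pi kc_0-6I_k+\cdots,
$$
where the action $I_k$ equals $|\hat q(k)|^2/2\pi k$ to leading order, and the dots are of higher order.

Let $(l_k)$ be a nonzero, finitely supported sequence of integers. The function $\alpha\mapsto\sum_kl_k\Omega_k(\alpha V)$ is real-analytic on $\mathbb R$. The coefficient of $\alpha^2$ in its Taylor series at $0$ is
$$
-\frac3\pi\sum_k\frac{l_k}k\,|\hat V(k)|^2,
$$
which is nonzero by hypothesis. So the function has only countably many zeros.

For all $\epsilon$ outside a countable set, the frequencies are therefore rationally independent. By Weyl's theorem, every KdV orbit on $\mathcal T_\epsilon$ is then equidistributed for Haar measure. This completes the proof. $\square$

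### 4.4. Proof of Corollary 1.6

We have already proved (1.6) and (1.7). Expanding (1.4) at infinity gives
$$
\frac{\kappa}{\sqrt z}=1-\frac q{2z}+O(z^{-2}),\qquad q=b-2\int_a^b\xi\,d\lambda\in[2a-b,b].
$$
The coefficient of $(z_1\cdots z_m)^{-1}$ in $\prod_i\kappa(z_i)/\sqrt{z_i}$ is thus $(-q/2)^m$. Taking expectations and using (1.5) gives the formula for the moments. $\square$
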